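\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}
\newtheorem*{WSC}{Weighted Singer Conjecture}
\theoremstyle{remark}
\newtheorem*{Remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\bq}{\mathbf q}
\newcommand{\bp}{\mathbf p}
\newcommand{\br}{\mathbf r}
\newcommand{\one}{\mathbf 1}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cS}{\mathcal S}
\newcommand{\F}{\mathbb F}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rk}{\operatorname{rk}}

\title[Monotonicity and spectral gaps in weighted $L^2$-homology]{Monotonicity and spectral gaps in the weighted $L^2$-homology of Coxeter groups}
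\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every Coxeter group we prove that the lowest and highest degrees of nonzero weighted $L^2$-homology are nondecreasing in the Hecke parameter, apart from finitely many exceptional values, and that the Laplacian has a spectral gap outside this range of degrees. We deduce that the Weighted Singer Conjecture is invariant under quasi-isometry. We prove the conjecture, with a spectral gap, in all dimensions for cocompact hyperbolic reflection groups and for Coxeter groups quasi-isometric to right-angled ones.
\end{abstract}

\maketitle

\section{Introduction}

Let $(W,S)$ be a Coxeter system with $S$ finite, and let $\Sigma$ be its Davis complex. A \emph{multiparameter} is a tuple $\bq=(q_s)_{s\in S}$ of positive reals that is constant on conjugacy classes. Products, quotients and inequalities of multiparameters are taken coordinatewise, and a positive real $q$ is regarded as a constant multiparameter. Each $\bq$ determines a weighted $L^2$-chain complex of $\Sigma$, with Laplacians $\Delta^{\bq}_j$. The kernel of $\Delta_j^{\bq}$ has a dimension $b_j^{\bq}$ over the Hecke--von Neumann algebra \cite{Dy,DDJO}. For $\bq=\one$ these are the $L^2$-Betti numbers of $W$, and for integral $\bq$ they are the $L^2$-Betti numbers of buildings of type $(W,S)$.

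How do these numbers depend on $\bq$? This question led Okun and Scott \cite{OS} to their Weighted Atiyah Conjecture, which they proved for the infinite dihedral group. In that example dimensions are rational functions away from two curves, and the homology of $\Sigma$ passes from degree $0$ to degree $1$ across one of them. For a general group, Davis, Dymara, Januszkiewicz and Okun \cite{DDJO} computed the homology when $\bq$ or $\bq^{-1}$ lies in the closed region of convergence of the growth series. Much less is known between these two regions, where the main open problem is the following \cite[Conjecture~14.7]{DDJO}.

\begin{WSC}
Suppose the nerve of $(W,S)$ is a triangulation of $S^{n-1}$. Then $b_j^{\bq}=0$ whenever $j>n/2$ and $\bq\le\one$.
\end{WSC}

Poincar\'e duality gives $b_j^{\bq}=b_{n-j}^{1/\bq}$ \cite{Dy}, so an equivalent assertion is that $b_j^{\bq}=0$ for $j<n/2$ and $\bq\ge\one$. The conjecture was proved for $n\le 2$ in \cite{Dy}, and for right-angled groups with $n\le4$ in \cite{DDJO}. Mogilski \cite{Mo} treated further groups with $n\le 4$, including all those with flag nerve. Mogilski and Schreve \cite{MS} treated right-angled groups with $n=6,8$ whose nerves are barycentric subdivisions.

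Our first theorem applies to all Coxeter groups. It says that vanishing at finitely many parameters, one for each degree, forces a spectral gap at every parameter beyond them.

\begin{ThmA}
Let $(W,S)$ be any Coxeter system, and let $n=\dim\Sigma$.
\begin{enumerate}
\item Suppose $\bp_0<\bp_1<\dots<\bp_k<\bq$ and $b_j^{\bp_j}=0$ for $0\le j\le k$. Then $\Delta_j^{\bq}$ is invertible for all $j\le k$.
\item Suppose $\bq<\bp_k<\dots<\bp_n$ and $b_j^{\bp_j}=0$ for $k\le j\le n$. Then $\Delta_j^{\bq}$ is invertible for all $j\ge k$.
\end{enumerate}
In particular, for real $q>0$ outside a finite set, the least and the greatest $j$ with $b_j^q\ne0$ are nondecreasing functions of $q$, and $\Delta^q_j$ is invertible for $j$ outside the interval they bound.
\end{ThmA}

The monotonicity statements of this kind that we know of concern degree $0$ \cite{Dy} and the top degree (a lemma of Mogilski, recalled in \cite[Section~3]{MS}). In those two degrees one can argue from an inclusion of weighted $L^2$-spaces. In other degrees the cycles and the boundaries grow together, and the inclusion alone says nothing.

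The Hecke algebra depends on the generating set, and it has no analogue for a general group quasi-isometric to $W$. Nevertheless, vanishing for $\bq>\one$ is a property of the large-scale geometry of $W$.

\begin{ThmB}
Let $W$ and $W'$ be quasi-isometric Coxeter groups. Suppose that $b_j^q(W')=0$ for all $j\le k$ and all $q$ in some interval $(1,1+\epsilon)$. Then the Laplacians $\Delta_j^{\bq}$ of $W$ are invertible for all $j\le k$ and all $\bq>\one$. In particular, the Weighted Singer Conjecture is a quasi-isometry invariant.
\end{ThmB}

\begin{ThmC}
Suppose the nerve of $(W,S)$ is a triangulation of $S^{n-1}$, and that one of the following holds:
\begin{enumerate}
\item $W$ is quasi-isometric to a right-angled Coxeter group;
\item $W$ is a cocompact reflection group in $\mathbb H^n$;
\item $n\le4$.
\end{enumerate}
Then the Weighted Singer Conjecture holds for $W$. Moreover, $\Delta_j^{\bq}$ is invertible if $j>n/2$ and $\bq<\one$, or if $j<n/2$ and $\bq>\one$.
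\end{ThmC}

Class (1) contains groups that are not right-angled in every dimension $n\ge2$. For example, take the right-angled group on any flag sphere, choose a simplex $J$, and relabel the edges of $J$ by any finite Coxeter matrix. The nerve does not change, and the kernel of the retraction onto $W_J$ is a right-angled Coxeter group of finite index \cite{BD}. The spectral gap also passes to buildings (Corollary~\ref{cor:bldg}).

We do not prove the conjecture for all Coxeter groups. By Theorem~A, what remains is to prove it along a sequence of real parameters tending to $1$.

Here is a summary of the argument. We view the chain complex for a parameter $\bp<\bq$ as a complex of modules over the Hecke algebra for $\bq$, with exponentially decaying coefficients (Section~\ref{s:hecke}). Such coefficients can be multiplied, at the price of an arbitrarily small loss of decay (Section~\ref{s:mult}). Vanishing of $b_j^{\bp}$ gives an approximate chain contraction in degree $j$, and a geometric series corrects it to an exact one. This uses up one step of the sequence $\bp_0<\dots<\bp_k$, and gives Theorem~A (Section~\ref{s:gap}). The construction tolerates a further loss of decay in each degree, and a quasi-isometry causes only such a loss. This gives Theorem~B (Section~\ref{s:qi}). For Theorem~C(1) we also need the vanishing of Betti numbers for right-angled groups. We prove this in Section~\ref{s:ra} by squaring cocycles in characteristic two.

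\begin{Remark}
The estimate in Section~\ref{s:mult} is a form of the rapid decay property. It rests on rapid decay for Coxeter groups \cite{Fe,CR} and on a theorem of Chen and Hu \cite{CH}. For right-angled Hecke algebras, inequalities of this type were studied in \cite{CKL}. Inverting operators inside algebras of rapidly decreasing functions goes back to Jolissaint \cite{Jo}. Section~\ref{s:ra} is inspired by the characteristic two argument of Papadakis and Petrotou \cite{PP}, by the flat modules of Jaikin-Zapirain and Linton \cite{JL}, and by the mod $2$ form of the Singer Conjecture studied in \cite{AOS}.
\end{Remark}

\section{Hecke algebras and weighted chains}\label{s:hecke}

Let $\ell$ be the length function on $W$, and let $\cS$ be the set of subsets $J\subseteq S$ with $W_J$ finite. For a reduced expression $w=s_1\cdots s_d$, put $\bq^w=q_{s_1}\cdots q_{s_d}$. Let $\cH$ be the complex Hecke algebra for $\bq$, with standard basis $T_w$. The elements $t_w=(\bq^w)^{-1/2}T_w$ are orthonormal, and
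\begin{equation}\label{eq:mult}
t_st_y=\begin{cases}t_{sy}&\text{if }\ell(sy)>\ell(y),\\ t_{sy}+\rho_st_y&\text{if }\ell(sy)<\ell(y),\end{cases}
\qquad \rho_s=q_s^{1/2}-q_s^{-1/2}.
\end{equation}
Let $\cN$ be the von Neumann algebra of $\cH$, with its trace $\tau$. For a multiparameter $\br$, let $E(\br)$ be the Hilbert space of formal sums $x=\sum x_wt_w$ with
\[\|x\|_{\br}^2=\sum_w|x_w|^2\,\br^w<\infty.\]
Thus $E(\one)=L^2_{\bq}W$. Left and right multiplication by any element of $\cH$ is bounded on every $E(\br)$.

For $J\in\cS$, let $h_J$ be the self-adjoint idempotent proportional to $\sum_{w\in W_J}(-1)^{\ell(w)}(\bq^w)^{-1}T_w$. Order $S$ and define
\[P_j=\bigoplus_{J\in\cS,\ |J|=j}\cH h_J .\]
The boundary map $\partial$ is the usual alternating sum of the inclusions $\cH h_J\subseteq\cH h_{J-s}$. Replacing $\cH$ by $E(\one)$ gives a complex $C_*(\bq)$ of Hilbert $\cN$-modules. Its reduced homology is the weighted $L^2$-homology of $\Sigma$, computed with Coxeter cells \cite[Lemma~20.6.21]{Da}. We put $\Delta^{\bq}=\partial\partial^*+\partial^*\partial$.

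To compare different parameters, write $x=\sum f(w)(\bq^w)^{-1}T_w$. Then $x=xh_J$ if and only if $f(ws)=-f(w)$ for all $w\in W$ and $s\in J$. Such a function is an ordinary chain on the cells $wW_J$ of $\Sigma$. This identifies $P_*$ with the cellular chain complex of $\Sigma$. It identifies $C_*(\bq)$ with the possibly infinite chains satisfying $\sum|f(w)|^2/\bq^w<\infty$, and the boundary map is now independent of $\bq$. Since $\|x\|^2_{\bq/\bp}=\sum|f(w)|^2/\bp^w$, we have the following.

\begin{lemma}\label{lem:identify}
For every multiparameter $\bp$ there are isomorphisms
\[C_j(\bp)\cong\bigoplus_{|J|=j}E(\bq/\bp)\,h_J\]
that commute with $\partial$ and carry the finitely supported chains onto $P_j$. Here $E$, $h_J$ and $P_j$ are formed with respect to $\bq$.\qed
\end{lemma}

Suppose that $\partial K+K\partial=1$ on $C_j(\bq)$ for some bounded operators $K$. Then $\|x\|\le C(\|\partial x\|+\|\partial^*x\|)$, so $\Delta_j^{\bq}$ is invertible. Our task is to construct such operators.

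\section{Multiplication of decaying elements}\label{s:mult}

Fix a reduced expression $w=s_d\cdots s_1$ for each $w\in W$. For $I\subseteq\{1,\dots,d\}$, let $w_I$ be the product obtained by omitting the letters indexed by $I$. Let $u_i$ be the product obtained from $s_{i-1}\cdots s_1$ in the same way. Call $I$ \emph{admissible} for $(w,y)$ if $\ell(s_iu_iy)<\ell(u_iy)$ for all $i\in I$. Iterating \eqref{eq:mult} gives
\begin{equation}\label{eq:fold}
t_wt_y=\sum_{I\text{ admissible}}\Big(\prod_{i\in I}\rho_{s_i}\Big)t_{w_Iy}.
\end{equation}

We use three known facts. The constants depend only on $(W,S)$.
\begin{enumerate}
\item[(a)] There is a polynomial $Q$ such that $\|a*b\|_2\le Q(d)\|a\|_2\|b\|_2$ for functions on $W$, whenever $a$ is supported on elements of length at most $d$ \cite{Fe,CR}.
\item[(b)] A family of pairwise crossing walls of $\Sigma$ has at most $N'$ members \cite{NR}.
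\item[(c)] For equal parameters, the structure constants of the basis $t_w$ are polynomials in $\rho$ of degree at most $N$. This is Lusztig's boundedness conjecture, proved in \cite{CH}.
\end{enumerate}
There is no cancellation in \eqref{eq:fold} when $\rho$ is an indeterminate, so (c) says that every admissible set has at most $N$ elements.

For nonnegative functions $a,b$ on $W$, define
\[(a\star b)(z)=\sum a(w)b(y),\]
where the sum is over triples $(w,y,I)$ with $I$ admissible and $w_Iy=z$.

\begin{lemma}\label{lem:rd}
There is a polynomial $Q_1$ such that $\|a\star b\|_2\le Q_1(d)\|a\|_2\|b\|_2$ whenever $a$ is supported on elements of length at most $d$.
\end{lemma}

\begin{proof}
Let $\ell(w)\le d$ and $I=\{i_1<\dots<i_m\}$ with $m\le N$. Attach to $(w,I)$ the tuple of reflections
\[\omega=(r_1,\dots,r_m),\qquad r_j=u_{i_j}^{-1}s_{i_j}u_{i_j}.\]
Each $r_j$ has length at most $2d$. Put $v_j=r_{j-1}\cdots r_1$. Reinserting the omitted letters one at a time gives
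\[s_{i_j-1}\cdots s_1=u_{i_j}v_j\qquad\text{and}\qquad w=w_I\,r_m\cdots r_1 .\]

Suppose $I$ is admissible for $(w,y)$, and write $i=i_j$. The wall of $s_i$ separates $u_iy$ from the identity. It does not separate $u_iv_j$ from the identity, because the expression for $w$ is reduced. Translating by $u_i^{-1}$, we find that $y$ belongs to
\[Y_\omega=\{y:\text{for every $j$, the wall of $r_j$ separates $y$ from $v_j$}\}.\]

We claim that a given $y$ lies in $Y_\omega$ for only polynomially many $\omega$. Suppose $r_1,\dots,r_{j-1}$ have been chosen. The wall of $r_j$ separates the identity from $v_j$ or from $y$. The first case allows at most $\ell(v_j)\le2Nd$ choices. For the second, (b) and Dilworth's theorem divide the walls separating the identity from $y$ into at most $N'$ nested chains. If the wall of $r$ is the $l$th member of a chain, then the first $l$ members separate the identity from $r$, so $l\le\ell(r)$. This allows at most $2N'd$ choices, and the claim follows.

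Let $b_\omega$ be the restriction of $b$ to $Y_\omega$. Let $a_\omega(g)$ be the sum of $a(w)$ over the pairs $(w,I)$ that have tuple $\omega$ and $w_I=g$. Then $a_\omega$ is supported on elements of length at most $d$, and
\[a\star b\le\sum_\omega a_\omega*b_\omega .\]
The pair $(g,\omega)$ determines $w$, and each $w$ admits at most $(d+1)^N$ sets $I$. Hence $\sum\|a_\omega\|_2^2\le(d+1)^{2N}\|a\|_2^2$. By the claim, $\sum\|b_\omega\|_2^2$ is at most a polynomial in $d$ times $\|b\|_2^2$. Now apply (a) to each term and use the Cauchy--Schwarz inequality.
\end{proof}

\begin{proposition}\label{prop:mult}
If $\br>\br'\ge\one$, there is a constant $C$ such that
\[\|xy\|_{\br'}\le C\,\|x\|_{\br}\,\|y\|_{\br'}\qquad\text{for all }x\in E(\br),\ y\in E(\br').\]
In particular $E(\br)\subseteq\cN$ for $\br>\one$.
\end{proposition}

\begin{proof}
Put $a(w)=|x_w|(\br'^{\,w})^{1/2}$ and $b(v)=|y_v|(\br'^{\,v})^{1/2}$. Since $\br'\ge\one$, we have $\br'^{\,w_Iv}\le\br'^{\,w}\br'^{\,v}$. The coefficients in \eqref{eq:fold} are uniformly bounded by (c), so $\|xy\|_{\br'}\le C_0\|a\star b\|_2$. There is $\theta<1$ such that the restriction of $a$ to elements of length $d$ has norm at most $\theta^d\|x\|_{\br}$. By Lemma~\ref{lem:rd} we may take $C=C_0\sum_dQ_1(d)\theta^d$.
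\end{proof}

\section{Contractions and spectral gaps}\label{s:gap}

We prove a slightly stronger form of Theorem~A(1), which will also give Theorem~B. Note that $C_j(\bp)\subseteq C_j(\bp')$ when $\bp\le\bp'$.

\begin{proposition}\label{prop:stair}
Suppose that
\[\bp_0\le\bp_0'<\bp_1\le\bp_1'<\dots<\bp_k\le\bp_k'<\bq,\]
and that for each $j\le k$ every cycle in $C_j(\bp_j)$ is a limit of boundaries in $C_j(\bp_j')$. Then $C_*(\bq)$ has a chain contraction in degrees at most $k$, given by matrices over $\cN$. Hence $\Delta_j^{\bq}$ is invertible for $j\le k$.
\end{proposition}

\begin{proof}
Choose $\bp_{k+1}$ with $\bp'_k<\bp_{k+1}<\bq$. All products are taken in the algebra $\cN$ for the parameter $\bq$. We write module maps as matrices acting on the right. Their rows and columns are indexed by spherical subsets, and the $(J,J')$ entry lies in $h_J\cN h_{J'}$. The identity matrix has diagonal entries $h_J$, and $\partial_j$ is a matrix over $\cH$.

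Starting from $K_{-1}=0$, we construct matrices $K_j$ over $E(\bq/\bp_{j+1})$ such that
\begin{equation}\label{eq:contr}
K_j\partial_{j+1}+\partial_jK_{j-1}=1 .
\end{equation}
Suppose $K_{j-1}$ has been found, and put $\Pi=1-\partial_jK_{j-1}$. Equation \eqref{eq:contr} in degree $j-1$ gives $\Pi\partial_j=0$. So by Lemma~\ref{lem:identify}, the rows of $\Pi$ are cycles in $C_j(\bp_j)$.

By hypothesis, these rows can be approximated in $C_j(\bp'_j)$ by boundaries of finitely supported chains. We may multiply the chain for row $J$ on the left by $h_J$, since this operation is bounded and fixes that row of $\Pi$. We obtain a matrix $A$ over $\cH$ for which the entries of
\[R=\Pi-A\partial_{j+1}\]
are as small as we like in $E(\bq/\bp_j')$.

We have $\bq/\bp'_j>\bq/\bp_{j+1}>\one$. By Proposition~\ref{prop:mult}, we can therefore arrange that left multiplication by $R$ has norm less than $1$ on matrices over $E(\bq/\bp_{j+1})$. Then
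\[K_j=\sum_{m\ge0}R^mA\]
converges in that space. Since $R\partial_j=0$, we have $R\Pi=R$, and so
\[K_j\partial_{j+1}=\sum_{m\ge0}R^m(\Pi-R)=\Pi .\]
This is \eqref{eq:contr}. The entries of each $K_j$ lie in $\cN$ by Proposition~\ref{prop:mult}.
\end{proof}

\begin{proof}[Proof of Theorem~A]
Part (1) is the case $\bp'_j=\bp_j$ of Proposition~\ref{prop:stair}.

For (2), let $\bp>\bq$. The inner product of $E(\one)$ makes $E(\bp/\bq)$ dual to $E(\bq/\bp)$. By Lemma~\ref{lem:identify}, the complex $\bigoplus E(\bp/\bq)h_J$ with differential $\partial^*$ is therefore dual to $C_*(\bp)$. Its reduced cohomology in degree $j$ vanishes exactly when $b_j^{\bp}=0$. Now repeat the proof of Proposition~\ref{prop:stair} with $\partial^*$ in place of $\partial$. The induction starts in degree $n$ and descends, using the spaces
\[E(\bp_n/\bq)\subseteq E(\bp_{n-1}/\bq)\subseteq\cdots .\]

For the last assertion, let $\lambda_k\in[0,\infty]$ be the infimum of those $p>0$ such that $\Delta_j^q$ is invertible for all $j\le k$ and all $q>p$. Put $\lambda_{-1}=0$. The sequence $\lambda_k$ is nondecreasing. We have $\lambda_n=\infty$, since the weighted Euler characteristic is the nonzero rational function $1/W(q)$ \cite{Dy}.

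Let $\lambda_{k-1}<q<\lambda_k$. Then $\Delta_j^q$ is invertible for $j<k$. If $b_k^q$ were zero, we could apply (1) with $\lambda_{k-1}<p_0<\dots<p_k=q$ and conclude that $\lambda_k\le q$. So on the interval $(\lambda_{k-1},\lambda_k)$ the least degree of nonzero homology is exactly $k$. The greatest degree is handled in the same way, using (2).
\end{proof}

The following consequence has only unweighted hypotheses.

\begin{corollary}\label{cor:unweighted}
Suppose that $\Delta_j^{\one}$ is invertible for $j<k$ and that $b_k^{\one}=0$. Then $\Delta_j^{\bq}$ is invertible for all $j\le k$ and $\bq>\one$.
\end{corollary}

\begin{proof}
In the orthonormal basis given by the cells, $\Delta_j^p$ has bounded propagation, and its entries are continuous in $p$, uniformly over the cells. So it is norm continuous in $p$. For $j<k$ it therefore remains invertible when $p$ is near $1$. Apply Theorem~A(1) with $p_0<\dots<p_{k-1}<p_k=1$ all near $1$.
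\end{proof}

\section{Quasi-isometries}\label{s:qi}

Let $\phi:W\to W'$ be a quasi-isometry with quasi-inverse $\psi$, and let $\lambda\ge1$ be a multiplicative constant for both. The complexes $\Sigma$ and $\Sigma'$ are contractible and cocompact. So integral cycles with bounded coefficients and support of bounded diameter have uniformly bounded fillings. Induction over skeleta, as in \cite{Ge}, then gives integral chain maps
\[f:C_*(\Sigma)\to C_*(\Sigma'),\qquad g:C_*(\Sigma')\to C_*(\Sigma)\]
and a homotopy $h$ with $gf-1=\partial h+h\partial$. There is a similar homotopy for $fg$. These maps have uniformly bounded coefficients, and they lie at bounded distance from $\phi$, $\psi$ and the identity, respectively. In particular they are proper, so
\begin{equation}\label{eq:Hc}
H_c^*(\Sigma;\F_2)\cong H_c^*(\Sigma';\F_2).
\end{equation}

\begin{proof}[Proof of Theorem~B]
For real $p>1$, the squared norm on $C_j(p)$ is equivalent to $\sum_c|z(c)|^2p^{-d(c)}$, where $d(c)$ is the distance from the cell $c$ to the identity. We have $\ell(\phi(w))\ge\ell(w)/\lambda-\text{const}$, and the fibers of $\phi$ are uniformly finite. The same holds for $\psi$. Hence the maps
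\[f:C_*(\Sigma;p)\to C_*(\Sigma';p^\lambda),\qquad g:C_*(\Sigma';p^\lambda)\to C_*(\Sigma;p^{\lambda^2})\]
are bounded, and $h$ is bounded on $C_*(\Sigma;p)$.

Suppose $p^\lambda<1+\epsilon$, and let $z\in C_j(\Sigma;p)$ be a cycle with $j\le k$. By hypothesis $fz=\lim\partial y_m$ in $C_j(\Sigma';p^\lambda)$. Therefore
\[z=\lim\partial(gy_m-hz)\quad\text{in }C_j(\Sigma;p^{\lambda^2}).\]
Given $\bq>\one$, choose real numbers $p_j>1$ so close to $1$ that $p_j^{\lambda}<1+\epsilon$ and $p_j^{\lambda^2}<\bq$, and such that $p_j^{\lambda^2}<p_{j+1}$. Proposition~\ref{prop:stair} applies with $p_j'=p_j^{\lambda^2}$.

Finally, suppose both nerves are spheres. By \eqref{eq:Hc} they have the same dimension. If the conjecture holds for $W'$, we have just proved its dual form for $W$ at all $\bq>\one$. It follows for $\bq\ge\one$ because $b_j^{\bq}$ is continuous in $\bq$ \cite[Theorem~7.7]{DDJO}.
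\end{proof}

\section{Right-angled groups}\label{s:ra}

In this section $W$ is right-angled, $\F=\F_2$, and unadorned tensor products are over $\F$. We shall prove the following.

\begin{proposition}\label{prop:ra}
If $H_c^j(\Sigma;\F)=0$ for $j\le2k$, then $b_j^{\bq}=0$ for all $j\le k$ and $\bq\ge\one$.
\end{proposition}

Let $G$ be the commutator subgroup of $W$. It has finite index and acts freely on $\Sigma$. For $s\in S$, let $W_{\mathrm{lk}(s)}$ be generated by the other elements of $S$ that commute with $s$. The kernel of the retraction $G\to W_{S-s}$ acts freely on the tree of the splitting
\[W=W_{S-s}*_{W_{\mathrm{lk}(s)}}\big(W_{\mathrm{lk}(s)}\times\langle s\rangle\big),\]
so this kernel is free. Deleting the generators one at a time gives a series $1=G_0\le\dots\le G_m=G$ of normal subgroups of $G$ with free quotients $G_i/G_{i-1}$.

Let $D'*F$ be a crossed product of a division ring and a free group. We recall three facts about it.
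\begin{itemize}
\item It is a free ideal ring, hence hereditary. Inverting all full matrices gives a division ring $D$, its universal field of fractions \cite{Co,LL}.
\item $\Tor_1^{D'*F}(D,D)=0$ \cite[Chapter~4]{Sc}.
\item For a bi-invariant order on $F$, the ring $D$ embeds over $D'*F$ in the Malcev--Neumann ring $D'((F))$ of series with well-ordered support \cite{Le,LL}.
\end{itemize}
Put $D_0=\F$, and let $D_i$ be the universal field of fractions of $D_{i-1}*(G_i/G_{i-1})$. Automorphisms and anti-automorphisms preserve full matrices. So conjugation by $G$ and the inversion $g\mapsto g^{-1}$ extend uniquely to each $D_i$. In particular the next crossed product is defined at every stage.

\begin{lemma}\label{lem:flat}
With the diagonal action, $D_i\otimes D_i$ is a flat $\F G_i$-module.
\end{lemma}

\begin{proof}
Using the inversion, it suffices to show that
\[\Tor_p^{\F G_i}(D_i\otimes M,\,D_i)=0\]
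for $p>0$ and all $\F G_i$-modules $M$. Here the right action is $(a\otimes m)g=ag\otimes g^{-1}m$. This is clear for $i=0$. For the inductive step, write
\[N=G_{i-1},\quad F=G_i/N,\quad D'=D_{i-1},\quad D=D_i,\quad B=D'*F.\]
The ring $D$ is free as a right $D'$-module, and $B=\F G_i\otimes_{\F N}D'$. By induction,
\[\Tor^{\F G_i}_p(D\otimes M,B)=\Tor_p^{\F N}(D\otimes M,D')=0\quad\text{for }p>0.\]
So the groups in question are $\Tor_p^B(X,D)$, where
\[X=(D\otimes M)\otimes_{\F N}D'=D\otimes_{D'}Z,\qquad Z=(D'\otimes M)\otimes_{\F N}D'.\]
Since $B$ is hereditary, they vanish for $p\ge2$, and $\Tor_1^B(-,D)$ preserves injections. This functor vanishes on right $D$-modules. It is therefore enough to embed $X$ in a right $D$-module.

The right $B$-module $B\otimes_{D'}Z=(B\otimes M)\otimes_{\F G_i}B$ is graded by $F$ through its first factor. Let $\widehat X$ be its completion, consisting of series with well-ordered support. As for any graded module, the action extends to $D'((F))$. Hence $\widehat X$ is a right $D$-module. The natural $B$-linear maps
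\[X=D\otimes_{D'}Z\longrightarrow D'((F))\otimes_{D'}Z\longrightarrow\widehat X\]
are injective, as one sees by choosing a basis of $Z$ over $D'$.
\end{proof}

Give $\Sigma$ its barycentric triangulation, in which $G$ preserves the ordering of the vertices of each simplex. For an $\F G$-module $V$, let $H^*(V)$ be the cohomology of $\Hom_G(C_*(\Sigma),V)$.

\begin{lemma}\label{lem:square}
If $H^j(V\otimes V)=0$ for $j\le2k$, then $H^j(V)=0$ for $j\le k$.
\end{lemma}

\begin{proof}
By induction we may assume $H^j(V)=0$ for $j<k$. Let $\nu$ be the sum of the identity and the flip on $V\otimes V$. Then $\nu^2=0$. There is a $G$-equivariant surjection $\pi:\ker\nu\to V$ with kernel $\operatorname{im}\nu$, given by $\pi(v\otimes v)=v$. On inhomogeneous cochains with values in $V\otimes V$, the operator $\delta=d+\nu$ has square zero.

Let $z$ be a $k$-cocycle with values in $V$. Steenrod's products \cite{St} are natural for ordered complexes, so they give equivariant cochains $c_{2k-i}=z\cup_iz$ of degree $2k-i$, for $0\le i\le k$. They satisfy
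\[dc_{2k}=0,\qquad dc_{p}=\nu c_{p+1}\quad(k\le p<2k),\qquad c_k(\sigma)=z(\sigma)\otimes z(\sigma).\]
Thus $c=c_k+\dots+c_{2k}$ satisfies $\delta c=0$.

The top component of a $\delta$-cycle is a $d$-cocycle. If its degree is at most $2k$, it is a coboundary by hypothesis, and we can remove it by adding a $\delta$-boundary. Repeating this step shows that $c=\delta y$ for some $y$.

Suppose the lowest component $y_p$ of $y$ has $p\le k-2$. Then $\nu y_p=0$ and $dy_p=\nu y_{p+1}$. So $\pi y_p$ is a cocycle, and hence a coboundary. The chain groups of $\Sigma$ are free over $G$, so we can write $y_p=du+\nu u'$ with $\nu u=0$. Adding $\delta(u+u')$ to $y$ removes $y_p$. We may therefore assume that $y$ has no components below degree $k-1$. Then $\nu y_{k-1}=0$ and $c_k=dy_{k-1}+\nu y_k$. Applying $\pi$ gives $z=d(\pi y_{k-1})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ra}]
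We begin with $\bq=\one$. Let $D=D_m$. By Lemma~\ref{lem:flat},
\[H^j(D\otimes D)=H_c^j(\Sigma;\F)\otimes_{\F G}(D\otimes D)=0\quad\text{for }j\le2k.\]
By Lemma~\ref{lem:square}, $H^j(D)=0$ for $j\le k$. It is now enough to know that the rank over $D$ of any matrix over $\mathbb ZG$ is at most its von Neumann rank.

The group $G$ embeds in a right-angled Artin group \cite{CW}. So it has a descending chain of normal subgroups $N_i$, with trivial intersection, such that each $Q_i=G/N_i$ is torsion-free nilpotent \cite{DK}. By \cite[Theorem~1.2 and Corollary~1.3]{Ja}, the ring $\F G$ has a universal division ring of fractions. The rank over it dominates the rank over $D$, and it is the limit of the ranks over the Ore fields of the rings $\F Q_i$. Therefore
\[\rk_D\le\lim_i\rk_{\F Q_i}\le\lim_i\rk_{\mathbb QQ_i}=\rk_{\cN G}.\]
For the second inequality, the Ore ranks are limits of normalized ranks of F{\o}lner truncations, and reduction mod $2$ cannot increase the rank of an integer matrix. For the equality, the Ore rank of $\mathbb QQ_i$ is its von Neumann rank \cite{El}, and we apply Schick's approximation theorem \cite{Sch}. Thus $b_j^{\one}=0$ for $j\le k$.

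For general $\bq$ we use induction on $k$. First we check the hypothesis for links. Let $L$ be the nerve, and let $L-T$ be the full subcomplex on $S-T$. By \cite[Theorem~8.5.1]{Da}, the group $H_c^j(\Sigma;\F)$ vanishes if and only if $\widetilde H^{j-1}(L-T;\F)=0$ for all $T\in\cS$. For $T$ a simplex of $\mathrm{lk}(s)$, possibly empty, there is a Mayer--Vietoris sequence
\[\widetilde H^{j-1}(L-(T\cup s))\to\widetilde H^{j-1}(\mathrm{lk}(s)-T)\to\widetilde H^{j}(L-T).\]
So the compactly supported cohomology for $W_{\mathrm{lk}(s)}$ vanishes in degrees at most $2k-1$. By induction, the weighted Betti numbers of $W_{\mathrm{lk}(s)}$ vanish in degrees at most $k-1$, for all parameters at least $\one$.

Now we raise the parameters from $1$, one at a time. Suppose that $\one\le\bq'\le\bq$, that these differ only at $s$, and that the conclusion holds for $\bq'$. The algebra $\cN$ is the graph product of the two-dimensional algebras generated by the projections $h_t$, where $\tau(h_t)=q_t/(1+q_t)$ \cite{CF,Ca}. Moreover $h_J=\prod_{t\in J}h_t$. Replace the algebra at $s$ by a three-dimensional commutative one, containing projections $h_s'\le h_s$ of traces $q'_s/(1+q_s')$ and $q_s/(1+q_s)$. The new graph product is a tracial von Neumann algebra that contains both Hecke--von Neumann algebras with their traces.

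Let $\cU$ be its algebra of affiliated operators. A weighted Betti number vanishes exactly when the corresponding homology with coefficients in $\cU$ does \cite[Chapter~8]{Lu}. Over $\cU$, the complex for $\bq'$ is a subcomplex of the complex for $\bq$. The quotient in degree $j$ is
\[\bigoplus_{J\in\mathrm{lk}(s),\ |J|=j-1}\cU\,h_J\,(h_s-h_s').\]
The projection $h_s-h'_s$ commutes with these $h_J$. So the quotient is a direct summand of the complex for $W_{\mathrm{lk}(s)}$, shifted by one. It is therefore exact in degrees at most $k$, and the long exact sequence gives $b_j^{\bq}=0$ for $j\le k$.
\end{proof}

\section{Buildings and the Weighted Singer Conjecture}\label{s:final}

Combining \eqref{eq:Hc}, Proposition~\ref{prop:ra} and Theorem~B gives a result that does not require $\Sigma$ to be a manifold.

\begin{corollary}\label{cor:depth}
Suppose that $W$ is quasi-isometric to a right-angled Coxeter group, and that $H_c^j(\Sigma;\F_2)=0$ for $j\le2k$. Then $\Delta_j^{\bq}$ is invertible for all $j\le k$ and $\bq>\one$.\qed
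\end{corollary}

Next we transfer spectral gaps to buildings.

\begin{corollary}\label{cor:bldg}
Let $X$ be the Davis realization of a building of type $(W,S)$ in which every $s$-panel has $q_s+1$ chambers. Suppose the hypothesis of Proposition~\ref{prop:stair} holds for $\bq$ and $k$. Then zero is not in the spectrum of the $\ell^2$-Laplacian of $X$ in degrees at most $k$. In particular, for the groups of Theorem~C and all $q_s\ge2$, this holds in every degree less than $n/2$.
\end{corollary}

\begin{proof}
The adjacency operators make the $\ell^2$-space $V$ of the set of chambers into a right $\cH$-module. The vector state of each chamber is $\tau$, so the action extends to $\cN$. The simplicial $\ell^2$-chain complex of $X$ is $V\otimes_{\cH}P'_*$. Here $P'_*$ is the simplicial chain complex of $\Sigma$, whose terms are sums of the projective modules $\cH a_J$, with $a_J$ the averaging idempotent of $W_J$.

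Since $\Sigma$ is contractible, $P_*$ and $P'_*$ are both projective resolutions of the one-dimensional module $T_s\mapsto q_s$. They are therefore homotopy equivalent over $\cH$. The contraction in Proposition~\ref{prop:stair} now shows that the unreduced $\ell^2$-homology of $X$ vanishes in degrees at most $k$. This is equivalent to invertibility of the Laplacians in those degrees. The last sentence follows from Theorem~C, proved next.
\end{proof}

\begin{proof}[Proof of Theorem~C]
Let $k$ be the largest integer less than $n/2$. We show that $\Delta_j^{\bq}$ is invertible for $j\le k$ and $\bq>\one$.

In case (1), $\Sigma$ is a contractible $n$-manifold, so $H^j_c(\Sigma;\F_2)=0$ for $j<n$. Corollary~\ref{cor:depth} applies.

In case (2), the Laplacian on $j$-forms of $\mathbb H^n$ has a spectral gap for $j<(n-1)/2$, and it has no kernel for $j\ne n/2$ \cite{Do}. The same holds for the cellular Laplacian \cite[Chapters~1 and~2]{Lu}. Since $k-1<(n-1)/2$, Corollary~\ref{cor:unweighted} applies.

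In case (3) we have $k\le1$. Also $b_k^{\one}=0$, because the unweighted Singer Conjecture holds for Coxeter groups in dimensions at most $4$; see \cite{OSc}. If $W$ is not amenable, then $\Delta_0^{\one}$ is invertible and Corollary~\ref{cor:unweighted} applies. If $W$ is amenable, it is virtually abelian. It is then quasi-isometric to a product of infinite dihedral groups, and we are in case (1).

By continuity, $b_j^{\bq}=0$ for $j<n/2$ and $\bq\ge\one$. By Poincar\'e duality, $b_j^{\bq}=0$ for $j>n/2$ and $\bq\le\one$. Theorem~A(2) then shows that $\Delta_j^{\bq}$ is invertible for $j>n/2$ and $\bq<\one$.
\end{proof}

\end{document}
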